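# Borsuk's number is at most $1.15^n$ in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for large $n$, every bounded set of positive diameter in $\mathbb R^n$ can be partitioned into at most $1.15^n$ parts of smaller diameter. The classical bound of Schramm and of Bourgain and Lindenstrauss is $(1.2247\ldots+o(1))^n$, and neither of their methods can reach the base $1.15$. In particular, Borsuk's number is exponentially smaller than Grünbaum's ball-covering number. The proof carries to high dimensions an idea of Damásdi and Ploscaru: the two ends of an antipodal pair cannot both have large sets of antipodes.

## 1. Introduction

Let $b(n)$ be the least integer such that every set of diameter $1$ in $\mathbb R^n$ can be partitioned into $b(n)$ sets of smaller diameter. Let $g(n)$ be the least integer such that every such set can be covered by $g(n)$ balls of diameter $1$.

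### Previous results

Kahn and Kalai [14] disproved Borsuk's conjecture that $b(n)=n+1$. The best lower bound valid for all large $n$ is $(1.3700\ldots+o(1))^{\sqrt n}$, due to Akhiiarov, Koshelev, Kupavskii and Raigorodskii [1]. Schramm [18] in 1988, and Bourgain and Lindenstrauss [8] in 1991, proved
$$b(n)\le\big(\sqrt{3/2}+o(1)\big)^n=(1.2247\ldots+o(1))^n .$$

Kalai [15, Problem 3.1] asked for a smaller base. Schramm identified $(4/3)^{n/2}=(1.1547\ldots)^n$ as the bound that would follow if spherical bodies of constant width were never exponentially smaller than caps of the same width [15, §3.2]. That hypothesis is false, as the example below shows.

The base $\sqrt{3/2}$ is still quoted as the record in November 2026 [7]. However, [5] cites two AI-originated notes, *An exponential improvement for Borsuk's problem* and *An improved upper bound for Borsuk's partition question*. I have not had access to them and do not know their constants, so I do not claim the first improvement on $\sqrt{3/2}$. The result below goes beyond every bound obtainable by either classical method.

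### The result

Put $\kappa=425/3042=0.139710\ldots$, and note that $\kappa<\log 1.15=0.139761\ldots$.

**Theorem 1.** There is an absolute constant $C$ such that, for all $n\ge1$ and $0<\eta\le 1/60$, every set of diameter $1$ in $\mathbb R^n$ can be partitioned into at most
$$\eta^{-2}\exp\big(\kappa n+C(\eta n+\sqrt n)\big)$$
sets of diameter at most $1-\eta$. In particular, $b(n)\le e^{\kappa n+O(\sqrt n)}$, and
$$b(n)\le 1.15^n\qquad\text{for all sufficiently large } n .$$

Thus Schramm's conditional bound $(4/3)^{n/2}$ holds unconditionally, with an exponential margin. The theorem does not decide whether $b(n)$ grows exponentially.

The two classical methods have the following limits.

* **Covering by balls.** Bourgain and Lindenstrauss bound $g(n)$. Arman, Bondarenko, Prymak and Radchenko [4, Theorem 1], improving [3], proved $g(n)\ge(1.160235\ldots-o(1))^n$.

* **Uniformly random illumination.** Schramm's bound is, up to polynomial factors, the reciprocal of the least Gaussian measure of the dual cone of a spherical set of diameter $\pi/3$. The set $\{(1,u)/\sqrt2: u\in\mathbb R^{n-1}_{\ge0},\ |u|=1\}$ has this diameter. If $z_-$ is the negative part of a standard Gaussian vector in $\mathbb R^{n-1}$, its dual cone has measure at most $\mathbb E e^{-|z_-|^2/2}=\big(\tfrac{1+2^{-1/2}}2\big)^{n-1}$. So this method cannot give a base below $4-2\sqrt2=1.1715\ldots$. The example is modelled on the orthant construction of [6]; see also [12].

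Combining Theorem 1 with [4] separates the problems of Borsuk and Grünbaum.

**Corollary 2.** For all large $n$ we have $b(n)\le 0.992^n g(n)$.

### The idea

Damásdi and Ploscaru [10] study nearly antipodal pairs in the plane. Their quadrilateral lemma implies that the neighbourhoods of the two ends of an edge of the antipodal graph cannot both be large. After discretising into $O(M)$ boxes, they deduce that each vertex has at most $M/t$ neighbours of degree at least $t$, and hence that the spectral radius is $O(\sqrt M)$. The same estimate shows that directing each edge towards its end of larger degree leaves all out-degrees at most $\sqrt M$.

We use this square-root saving for colouring. The logarithm of the degree is replaced by the statistical dimension [2] of a cone attached to each end of an edge. A quadrilateral inequality shows that the two dimensions sum to at most the ambient dimension (Section 2). We can therefore orient the graph so that every out-neighbourhood looks at most half-dimensional from each of its points. Sections 3 and 4 turn this into a lower-tail estimate for a Gaussian maximum, using Föllmer's drift [11, 17]. Section 5 builds independent sets by Gaussian thresholding, in the manner of Karger, Motwani and Sudan [16].

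Throughout, $\gamma$ is the standard Gaussian measure, logarithms are natural, and implied constants are absolute.

## 2. Orienting the antipodal graph

In Sections 2–5 we fix $0<\varepsilon\le1/10$ and a finite set $A$ of unit vectors in $\mathbb R^d$ such that
$$\langle x,y\rangle\ge0\qquad\text{for all }x,y\in A. \tag{1}$$
Let $G$ be the graph on $A$ in which $xy$ is an edge when $\langle x,y\rangle\le\varepsilon$. Let $N(x)$ be the neighbourhood of $x$. Section 6 reduces Theorem 1 to colouring such graphs.

For a closed convex cone $K$, let $\Pi_K$ be the nearest-point projection onto $K$. It satisfies
$$\langle z,\Pi_Kz\rangle=|\Pi_Kz|^2,\qquad \langle v,z\rangle\le |v|\,|\Pi_Kz|\quad(v\in K). \tag{2}$$
The *statistical dimension* of $K$ is $\delta(K)=\int|\Pi_Kz|^2\,d\gamma(z)$.

For each ordered pair $(x,y)$ of adjacent vertices, let $K_{xy}\subset\mathbb R^{d+1}$ be the convex cone generated by the vectors
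$$\big(y'-\tfrac5{12}y,\ \sqrt\varepsilon\big),\qquad y'\in N(x).$$

**Lemma 3 (quadrilateral inequality).** For every edge $xy$,
$$\delta(K_{xy})+\delta(K_{yx})\le d+1 .$$

*Proof.* Let $y'\in N(x)$, $x'\in N(y)$ and $\lambda=5/12$. By (1),
$$\langle y'-\lambda y,\,x'-\lambda x\rangle+\varepsilon\ \ge\ -\lambda\langle y',x\rangle-\lambda\langle y,x'\rangle+\varepsilon\ \ge\ (1-2\lambda)\varepsilon\ \ge\ 0 .$$
Hence $\langle u,v\rangle\ge0$ for all $u\in K_{xy}$ and $v\in K_{yx}$.

Given $z\in\mathbb R^{d+1}$, take $u=\Pi_{K_{xy}}z$ and $v=\Pi_{K_{yx}}(-z)$. By (2),
$$|u|^2+|v|^2=\langle u-v,z\rangle\le |u-v|\,|z|\le\big(|u|^2+|v|^2\big)^{1/2}|z| .$$
So $|u|^2+|v|^2\le|z|^2$. Integrating against $\gamma$ proves the lemma. ∎

By Lemma 3 we can fix an orientation of $G$ such that
$$x\to y\quad\Longrightarrow\quad \delta(K_{xy})\le\frac{d+1}2 . \tag{3}$$
Let $N^+(x)$ be the set of out-neighbours of $x$.

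## 3. An inequality on Wiener space

To use (3), we need a short vector of $K_{xy}$ that correlates well with an independent Gaussian vector. This section constructs it. The numerical parameters were chosen to make the low-degree cases in Lemma 4 nearly tight, and they are not claimed to be optimal. All terminating decimals in the definitions are exact.

Let $B,B',B''$ be independent standard Brownian motions in $\mathbb R^d$ on $[0,1]$, and put $\xi=B'_1$. Let $Y=Y(B)$ be a square-integrable $\mathbb R^d$-valued function of the path $B$. Define
$$Y_t=\mathbb E[Y\mid B_s,\ s\le t],\qquad w=\mathbb E\langle Y,B_1\rangle,\qquad \mathcal E=\mathbb E|Y|^2+\int_0^1\mathbb E|Y_t|^2\,dt .$$
For $\rho^2+\sigma^2\le1$, put
$$Y^{\rho,\sigma}=\mathbb E\Big[Y\big(\rho B+\sigma B'+\sqrt{1-\rho^2-\sigma^2}\,B''\big)\ \Big|\ B,\xi\Big].$$
In particular $Y^{1,0}=Y$. Our test vector is
$$V=7\,Y^{0.75,\;0.5}+5\,Y^{-0.25,\;0.86}-5\,Y .$$
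Finally, let $\bar Y(z)=\mathbb E[Y\mid B_1=z]$ and
$$R=\mathbb E\langle\bar Y(\zeta),\bar Y(\zeta')\rangle,$$
where $\zeta,\zeta'$ are jointly Gaussian standard vectors with cross-covariance $-0.68\,I$.

**Lemma 4.** We have $\mathbb E\langle V,\xi\rangle=7.8\,w$ and
$$\mathbb E|V|^2+19R\le34\,\mathcal E . \tag{4}$$

*Proof.* The path $W=\rho B+\sigma B'+\sqrt{1-\rho^2-\sigma^2}B''$ is a standard Brownian motion, and $\mathbb E[\xi\mid W]=\sigma W_1$. So $\mathbb E\langle Y^{\rho,\sigma},\xi\rangle=\sigma w$. Since $7\cdot0.5+5\cdot0.86=7.8$, the first claim follows.

**Step 1: chaos expansion.** We use the Wiener–Itô expansion and second quantisation [13, Chapters 4 and 7]. Write $Y=\sum_{k\ge0}I_k(f_k)/\sqrt{k!}$. Here $I_k$ is the $k$-fold Wiener integral, and $f_k$ is a symmetric kernel on $[0,1]^k$ with values in $(\mathbb R^d)^{\otimes(k+1)}$. Put
$$a_k=\Big|\int_{[0,1]^k} f_k\Big|^2\le\|f_k\|^2,\qquad u_k=1-\max(t_1,\dots,t_k),\qquad u_0=1 .$$
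Conditioning on the path up to time $t$ restricts $f_k$ to $[0,t]^k$. Conditioning on $B_1$ replaces $f_k$ by its mean. Together with Mehler's formula, this gives
$$\mathcal E=\sum_k\int(1+u_k)|f_k|^2,\qquad R=\sum_k(-0.68)^ka_k . \tag{5}$$

Let $P$ be the orthogonal projection of $L^2[0,1]$ onto the constants. The map $Y\mapsto Y^{\rho,\sigma}$ is the second quantisation of the contraction $f\mapsto(\rho f,\sigma\int f)$. Therefore
$$\mathbb E\langle Y^{\rho,\sigma},Y^{\rho',\sigma'}\rangle=\sum_k\big\langle f_k,(\rho\rho' I+\sigma\sigma'P)^{\otimes k}f_k\big\rangle, \tag{6}$$
where the operators act on the time variables.

Write $V=\sum_{i=1}^3c_iY^{\rho_i,\sigma_i}$, where the triples $(c_i,\rho_i,\sigma_i)$ are
$$(7,\,0.75,\,0.5),\qquad(5,\,-0.25,\,0.86),\qquad(-5,\,1,\,0).$$
Decompose $f_k$ orthogonally into $2^k$ components, each constant in some of the variables and of mean zero in each of the others. By (6), a component that is constant in exactly $j$ variables contributes to $\mathbb E|V|^2$ its squared norm times
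$$m_{k,j}=\sum_{i,i'}c_ic_{i'}(\rho_i\rho_{i'})^{k-j}(\rho_i\rho_{i'}+\sigma_i\sigma_{i'})^j=\sum_{l=0}^j\binom jl\Big(\sum_ic_i\rho_i^{k-l}\sigma_i^l\Big)^2 .$$
The last expression is nondecreasing in $j$. The component with $j=k$ has squared norm $a_k$.

Set $Q_k=m_{k,k}+19(-0.68)^k$, and $D_k=m_{k,k-1}$ for $k\ge1$. The terms with $k=0$ on the two sides of (4) are equal, because $Q_0=49+19=34\cdot2$. By (5), it remains to prove for each $k\ge1$ that
$$Q_ka_k+D_k\big(\|f_k\|^2-a_k\big)\le34\int(1+u_k)|f_k|^2 . \tag{7}$$

**Step 2: the coefficients.** Put $L_k=25-70(0.75)^k-50(-0.25)^k$. Then
$$\begin{aligned}
m_{k,k}&=49(0.8125)^k+25(0.8021)^k+70(0.2425)^k+L_k,\\
D_k&=27.5625(0.8125)^{k-1}+1.5625(0.8021)^{k-1}-13.125(0.2425)^{k-1}+L_k .
\end{aligned}$$
The first values, rounded up, are as follows.

| $k$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|---|---|
| $Q_k\le$ | 48.92 | 43.84 | 30.46 | 38.67 | 31.39 | 35.18 | 31.18 |
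| $D_k\le$ | 1 | 2.97 | 14.68 | 18.06 | 21.06 | 22.80 | 24.01 |

For $k\ge8$ we have
$$70(0.2425)^k+50(0.25)^k+19(0.68)^k\le10(0.75)^k,$$
since this holds at $k=8$. So for $k\ge 8$, both $Q_k$ and $m_{k,k}$ are at most
$$25+74(0.8125)^k-60(0.75)^k .$$
This sequence is decreasing for $k\ge1$ and is less than $33.1$ at $k=8$. Also $D_k\le m_{k,k}$.

Hence $\max(Q_k,D_k)\le34$, and (7) holds, for every $k\ge1$ other than $1,2,4,6$.

**Step 3: the cases $k=1,2,4,6$.** Choose $D$ with $D_k\le D<34$, and put
$$J=\int_{[0,1]^k}\frac{dt}{34-D+34u_k}.$$
By Cauchy–Schwarz, $a_k\le J\int(34-D+34u_k)|f_k|^2$. The left side of (7) is at most $(Q_k-D)a_k+D\|f_k\|^2$. So (7) follows once $(Q_k-D)J\le1$.

For $k=1$ take $D=1$. Then $34J=\log\frac{67}{33}<0.709$, and $47.92\cdot0.709<34$.

For $k=2$ take $D=3$. Then
$$34J=34\int_0^1\frac{2t\,dt}{65-34t}=2\Big(\frac{65}{34}\log\frac{65}{31}-1\Big)<0.832,$$
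and $40.84\cdot0.832<34$.

For the other two cases put $s=34-D$. By Cauchy–Schwarz again,
$$J=\frac1s\Big(1-34\int\frac{u_k}{s+34u_k}\Big)\le\frac1s\Big(1-\frac{34\,(\int u_k)^2}{s\int u_k+34\int u_k^2}\Big),$$
where $\int u_k=\frac1{k+1}$ and $\int u_k^2=\frac2{(k+1)(k+2)}$.

For $k=4$ take $D=19$. Then $J<0.0495$, and $19.67\cdot0.0495<1$.

For $k=6$ take $D=23$. Then $J<0.0683$, and $12.18\cdot0.0683<1$. ∎

## 4. The Gaussian maximum over an out-neighbourhood

Fix $x\in A$ with $N^+(x)\neq\emptyset$, and define
$$H(z)=\max_{y\in N^+(x)}\langle y,z\rangle,\qquad F(\tau)=-\log\int e^{-\tau H}\,d\gamma .$$
The function $H$ is convex and $1$-Lipschitz. Off a finite union of hyperplanes it is locally linear, with $\nabla H(z)\in N^+(x)$ and $H(z)=\langle\nabla H(z),z\rangle$.

**Proposition 5.** For every $\tau\ge0$,
$$F(\tau)-\frac{\tau^2}2\le(\kappa+\varepsilon)(d+1).$$

*Proof.* The case $\tau=0$ is trivial, so let $\tau>0$.

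**Step 1: a formula for $F$.** For $0\le t\le1$ put
$$\varphi(t,z)=-\frac1\tau\log\int e^{-\tau H(z+\sqrt{1-t}\,\zeta)}\,d\gamma(\zeta).$$
This function is continuous, with $\varphi(1,\cdot)=H$ and $\tau\varphi(0,0)=F(\tau)$. For $t<1$ it is smooth and satisfies
$$\partial_t\varphi+\tfrac12\Delta\varphi=\tfrac\tau2|\nabla\varphi|^2 . \tag{8}$$
Its gradient is the average of $\nabla H(z+\sqrt{1-t}\,\zeta)$ with respect to the probability measure proportional to $e^{-\tau H(z+\sqrt{1-t}\,\zeta)}d\gamma(\zeta)$. In particular $|\nabla\varphi|\le1$.

Consider the equation
$$dZ_t=dB_t-\tau\nabla\varphi(t,Z_t)\,dt,\qquad Z_0=0 .$$
Its drift is bounded, and locally Lipschitz for $t<1$. So it has a strong solution on $[0,1)$, which extends continuously to $t=1$.

By Girsanov's theorem $Z_1$ has a density. Thus $H$ is almost surely linear near $Z_1$, and
$$Y:=\nabla H(Z_1)\in N^+(x)$$
is a well-defined function of $B$. The description of $\nabla\varphi$ as an average shows that $\nabla\varphi(t,Z_t)\to Y$ almost surely as $t\to1$. We use the notation of Section 3 for this $Y$.

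Differentiating (8) in $z$ and applying Itô's formula shows that $\nabla\varphi(t,Z_t)$ is a local martingale. It is bounded, so $\nabla\varphi(t,Z_t)=Y_t$.

Put $\Lambda=\int_0^1\mathbb E|Y_t|^2dt$. Since $|Y|=1$, we have $\mathcal E=1+\Lambda$. Itô's formula for $\varphi(t,Z_t)$, together with (8), gives
$$\mathbb EH(Z_1)=\varphi(0,0)-\tfrac\tau2\Lambda .$$
On the other hand $Z_1=B_1-\tau\int_0^1Y_t\,dt$, so
$$\mathbb EH(Z_1)=\mathbb E\langle Y,Z_1\rangle=w-\tau\Lambda .$$
Comparing the two expressions, we obtain
$$F(\tau)-\frac{\tau^2}2=\tau w-\frac{\tau^2}2\,\mathcal E . \tag{9}$$
If $w\le0$ we are done, so assume $w>0$.

**Step 2: bounding $w$.** The vectors $Y^{\rho,\sigma}$ and $\bar Y$ are conditional expectations of points of $N(x)$, so they lie in $\operatorname{conv}N(x)$. This has two consequences.

First, $R\ge0$ by (1). Lemma 4 therefore gives $\mathbb E|V|^2\le34\,\mathcal E$.

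Second, $V/12\in\operatorname{conv}N(x)-\frac5{12}Y$, and hence
$$(V,\,12\sqrt\varepsilon)\in K_{xY}.$$

Extend $\xi$ by an independent coordinate to a standard Gaussian vector $\hat\xi\in\mathbb R^{d+1}$. It is independent of $Y$, and $x\to Y$. So (3) gives $\mathbb E|\Pi_{K_{xY}}\hat\xi|^2\le(d+1)/2$. By Lemma 4, (2) and Cauchy–Schwarz,
$$7.8\,w=\mathbb E\big\langle(V,12\sqrt\varepsilon),\hat\xi\big\rangle\le\big(34\,\mathcal E+144\,\varepsilon\big)^{1/2}\Big(\frac{d+1}2\Big)^{1/2}.$$
Since $\mathcal E\ge1$, the right side of (9) is at most
$$\frac{w^2}{2\mathcal E}\le\frac{34+144\,\varepsilon}{4\cdot7.8^2}\,(d+1)\le(\kappa+\varepsilon)(d+1),$$
because $34/(4\cdot7.8^2)=425/3042=\kappa$. ∎

## 5. A random independent set

**Proposition 6.** There is a random independent set $S$ of $G$ such that, for every $x\in A$,
$$\mathbb P(x\in S)\ge\exp\big(-\kappa d-O(\varepsilon d+\sqrt d)\big).$$

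*Proof.* Let $\zeta$ be a standard Gaussian vector in $\mathbb R^d$. Independently, let $T$ be uniform on $\{0,1,\dots,\lfloor5\sqrt d\rfloor\}$. Put
$$S=\{x\in A:\ \langle\zeta,x\rangle>T\ \text{ and }\ \langle\zeta,y\rangle\le T\text{ for all }y\in N^+(x)\}.$$
If $x\to y$ and $x\in S$, then $y\notin S$. So $S$ is independent.

Fix $x\in A$. If $N^+(x)$ is empty, then $x\in S$ with probability $1/2$ given $T=0$, which suffices. Otherwise let $H$ and $F$ be as in Section 4, and consider the probability measures
$$d\mu_\tau=e^{F(\tau)-\tau H}d\gamma\qquad(\tau\ge0).$$
The function $\tau\mapsto\int H\,d\mu_\tau$ is continuous and nonincreasing, since its derivative is $-\operatorname{Var}_{\mu_\tau}H$. Its value at $0$ lies in $[0,\sqrt d]$. So we can fix $\tau\in[0,\sqrt d]$ with
$$\int H\,d\mu_\tau=\tau .$$
Integration by parts gives
$$\int\langle z,x\rangle\,d\mu_\tau(z)=-\tau\int\langle\nabla H,x\rangle\,d\mu_\tau\in[-\tau\varepsilon,\,0].$$

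The measure $\mu_\tau$ has a log-concave density with respect to $\gamma$. By the Brascamp–Lieb inequality [9], every $1$-Lipschitz function has variance at most $1$ under such a measure. By Chebyshev's inequality, the set
$$\Omega=\{z:\ |H(z)-\tau|\le2,\ \ -\tau\varepsilon-2\le\langle z,x\rangle\le2\}$$
has $\mu_\tau(\Omega)\ge1/2$. Therefore
$$\gamma(\Omega)=\int_\Omega e^{\tau H-F(\tau)}d\mu_\tau\ge\tfrac12\exp\big(\tau^2-2\tau-F(\tau)\big).$$

Now translate $\Omega$ by $ax$, where
$$a=\frac{(1+\varepsilon)\tau+5}{1-\varepsilon}\le(1+3\varepsilon)\tau+6 .$$
Every $z\in\Omega+ax$ satisfies
$$H(z)\le\tau+2+a\varepsilon,\qquad \langle z,x\rangle\ge a-\tau\varepsilon-2=\tau+3+a\varepsilon .$$
So $x\in S$ whenever $\zeta\in\Omega+ax$ and $T=\lceil\tau+2+a\varepsilon\rceil$. This integer is at most $1.13\sqrt d+3.6\le5\sqrt d$, so $T$ takes that value with probability at least $1/(6\sqrt d)$.

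Finally,
$$\begin{aligned}
\gamma(\Omega+ax)&=\int_\Omega e^{-a\langle z,x\rangle-a^2/2}\,d\gamma(z)\ \ge\ e^{-2a-a^2/2}\,\gamma(\Omega)\\
&\ge\exp\Big(\frac{\tau^2}2-F(\tau)-O(\varepsilon d+\sqrt d)\Big).
\end{aligned}$$
Proposition 5 completes the proof. ∎

Let $p$ be the lower bound in Proposition 6, and take $\lfloor p^{-1}\log|A|\rfloor+1$ independent copies of $S$. The expected number of uncovered vertices is less than $1$, so some choice covers $A$. Hence the chromatic number of $G$ satisfies
$$\chi(G)\le(1+\log|A|)\exp\big(\kappa d+O(\varepsilon d+\sqrt d)\big). \tag{10}$$

## 6. Proof of Theorem 1

Let $X\subset\mathbb R^n$ have diameter $1$. By Jung's theorem, we may translate $X$ so that $|x|^2\le1/2$ for all $x\in X$. Let $X_0$ be a maximal $\eta$-separated subset of $X$. Then $|X_0|\le(3/\eta)^n$, and every point of $X$ lies within distance $\eta$ of $X_0$.

Put $t(x)=\sqrt{1/2-|x|^2}$. Split $X_0$ into at most $\lceil1/\eta\rceil$ layers, on each of which $t$ varies by at most $\eta$. Map each point to the unit vector
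$$\hat x=\frac{(\sqrt2\,x,\ \sqrt2\,t(x),\ \eta)}{\sqrt{1+\eta^2}}\in\mathbb R^{n+2}.$$
For $x,y$ in the same layer,
$$(1+\eta^2)\langle\hat x,\hat y\rangle=1-|x-y|^2-(t(x)-t(y))^2+\eta^2 .$$
The right side is nonnegative, and it is at most $6\eta$ when $|x-y|\ge1-3\eta$.

So the image of each layer satisfies (1). Apply (10) to it with $d=n+2$ and $\varepsilon=6\eta\le1/10$. Each colour class corresponds to a subset of $X_0$ of diameter at most $1-3\eta$. Over all layers, the number of classes is at most
$$\lceil1/\eta\rceil\,\big(1+n\log(3/\eta)\big)\exp\big(\kappa n+O(\eta n+\sqrt n)\big)\le\eta^{-2}\exp\big(\kappa n+C(\eta n+\sqrt n)\big).$$

Assign each point of $X$ to the class of a nearest point of $X_0$. The resulting parts have diameter at most $1-3\eta+2\eta=1-\eta$. This proves the first statement.

Taking $\eta=1/(60n)$ gives $b(n)\le e^{\kappa n+O(\sqrt n)}$. Since $\kappa<\log1.15$, this is at most $1.15^n$ for large $n$. ∎

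Taking $\eta$ to be a sufficiently small absolute constant instead shows that, for large $n$, the $1.15^n$ parts can have diameter bounded away from $1$ uniformly in $n$.
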